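\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[cm]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\fl}{(-\Delta)^s}
\newcommand{\ca}{\partial_t^\alpha}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\bf Optimal regularity and free boundaries in the obstacle problem\\ for fractional heat equations with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a regularity theory for the obstacle problem associated with $\ca u+\fl u=0$, for all $\alpha,s\in(0,1)$, when the solution starts from a smooth, nonnegative, compactly supported obstacle. The whole free boundary is a $C^{1,\beta}$ hypersurface in space-time, with no exceptional points. The optimal regularity in space is $C^{1+s}$ if $\alpha\le2s$, and $C^{1+\alpha}$ if $\alpha>2s$. In the critical case $\alpha=2s$ the solution leaves the obstacle with an explicit exponent that depends on the speed of the free boundary. Memory produces a second threshold: the time derivative is continuous if $\alpha\ge s$, while for $\alpha<s$ and in dimensions $d>2s$ it can jump, although the obstacle is fixed. The main tool is a H\"older estimate for quotients of solutions that is uniform with respect to a monotone absorption potential and requires no information on the contact set.
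\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Once an obstacle problem is known to be well posed, two questions come first: how regular the solution is, and what the boundary of the contact set looks like. In this paper we answer them for an evolution that has jumps in space and memory in time.

\noindent\textsc{The model. } Given $\alpha,s\in(0,1)$, we consider
\begin{equation}\label{eq:main}
 \min\{\ca u+\fl u,\;u-\varphi\}=0\quad\text{in }\R^d\times(0,\infty),\qquad u(\cdot,0)=\varphi .
\end{equation}
Throughout the paper the obstacle satisfies
\begin{equation}\label{eq:H}
 \varphi\in C^\infty_{\rm c}(\R^d),\qquad \varphi\ge0,\qquad\varphi\not\equiv0 .
\end{equation}
The fractional Laplacian has kernel $K(y)=C_{d,s}|y|^{-d-2s}$ and symbol $|\xi|^{2s}$. If a function is continued to $t\le0$ by its initial value, its Caputo derivative is
\begin{equation}\label{eq:marchaud}
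 \ca w(x,t)=\frac{\alpha}{\Gamma(1-\alpha)}\int_0^\infty\frac{w(x,t)-w(x,t-\sigma)}{\sigma^{1+\alpha}}\dd\sigma .
\end{equation}
We use this formula for barriers as well, whatever their past values. Del Teso, Quir\'os and Rossi \cite[Theorems 1.1 and 1.2]{dTQR} proved that \eqref{eq:main} has exactly one bounded continuous viscosity solution $u$, and that $\varphi\mapsto u$ is a contraction in $L^\infty$.

\noindent\textsc{Motivation. } The choice $u(\cdot,0)=\varphi$ corresponds to an American option with payoff $\varphi$, and it is the setting of the regularity theory for $\alpha=1$. In this interpretation, which is only formal for $\alpha<1$, the free boundary is the exercise boundary and the regularity of $u$ across it is the principle of smooth fit.

Two scalings compete with the natural one of the equation, $t\sim|x|^{2s/\alpha}$. A front moving with finite speed has $t\sim|x|$, which singles out $\alpha=2s$. A piece of the contact set that disappears at a nondegenerate point has $t\sim|x|^2$, which singles out $\alpha=s$. The second threshold is invisible without memory, since $s<1$. We will see that the behaviour of the solution changes at both.

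\noindent\textsc{Notation. } We write
\[
 \LL=\ca+\fl,\qquad \kappa=\frac{2s}{\alpha},\qquad f=-\fl\varphi,\qquad v=u-\varphi,\qquad\Omega=\{v>0\},
\]
and we set $v=0$ for $t\le0$. The contact set is $\Lambda=\{v=0,\,t>0\}$, and $\Omega_t,\Lambda_t$ are the time slices. The free boundary is $\partial\Omega\cap\{t>0\}$. Points of space-time are denoted by $z=(x,t)$, and $*$ is convolution in $x$. Unless we say otherwise, solutions of $\LL w=g$ vanish for $t\le0$, and the equation means $\LL w=g\mathbf 1_{\{t>0\}}$ in the sense of distributions. We work up to an arbitrary time $t_1$. The constants $c,C>0$ may depend on $d,s,\alpha,\varphi,t_1$ and, in local statements, on a compact set. They never depend on the penalization parameter $\veps$.

\noindent\textsc{Background and related work. } For the stationary problem, the optimal $C^{1+s}$ regularity and the regularity of the free boundary near regular points are due to Caffarelli, Salsa and Silvestre \cite{CSS}, after \cite{Sil}. For $\alpha=1$, Caffarelli and Figalli \cite{CF} proved $C^{1+s}$ regularity in space. The free boundary was then studied near regular points by Barrios, Figalli and Ros-Oton \cite{BFR} for $s>1/2$, and by Figalli, Ros-Oton and Serra \cite{FRS} for $s\ge1/2$, with a speed-dependent exponent when $s=1/2$. For $s<1/2$, Ros-Oton and Torres-Latorre \cite{RT} showed that solutions are $C^{1,1}$ and that the whole free boundary is a $C^{1,\beta}$ graph in the time direction. In these problems, as in the classical Stefan problem \cite{CFr}, $\partial_tu$ is continuous. Jumps are known to occur when the obstacle moves; see \cite{ACM}.

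Much less is available for $\alpha<1$. The estimates of \cite{dTQR} give Lipschitz continuity with respect to $x$ and $t^\alpha$, and the variational theory of \cite{LS} gives H\"older continuity in time. Interior H\"older estimates for equations without obstacle were obtained in \cite{ACV,Allen}. We know of no earlier result on the differentiability of $u$ across the free boundary of \eqref{eq:main}, or on the free boundary itself. There are two obstructions. The kernel of $\LL$ is singular in $\R^{d+1}$, and the Harnack inequality fails when $d\ge2s$ \cite{DKSZ}. Moreover, the value of $\ca u(x,t)$ involves the entire past of $u$ at the same point $x$, so that irregularities created by the free boundary are carried into $\Omega$.

\noindent\textsc{Main results and ideas of the proofs. } Our first result describes the free boundary.

\begin{theorem}[Free boundary]\label{thm:FB}
Let $\alpha,s\in(0,1)$ and assume \eqref{eq:H}. There is a continuous function $\tau:\R^d\to[0,\infty]$ such that $\Omega=\{t>\tau(x)\}$. In the open set $U=\{0<\tau<\infty\}$ the function $\tau$ is locally semiconcave, and
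\[
 \tau\in C^{1,\beta}_{\rm loc}(U)\quad\text{for some }\beta=\beta(d,s,\alpha)>0 .
\]
Thus the whole free boundary is a $C^{1,\beta}$ hypersurface of $\R^d\times(0,\infty)$. For almost every $t$, the set $\{\tau=t,\ \nabla\tau=0\}$ has zero $\mathcal H^{d-1}$ measure, and it is empty if $d\le2$.
\end{theorem}

We call a free boundary point $(x_0,\tau(x_0))$ \emph{regular} if $\nabla\tau(x_0)\neq0$, and \emph{singular} otherwise. Near a regular point the slice $\partial\Omega_t$ is a $C^{1,\beta}$ hypersurface of $\R^d$ that moves with speed $1/|\nabla\tau|$.

\begin{theorem}[Optimal regularity]\label{thm:reg}
Let $\alpha,s\in(0,1)$ and assume \eqref{eq:H}.
\begin{enumerate}[\rm(a)]
\item For every $t_1>0$ we have $\sup_{0\le t\le t_1}\|u(\cdot,t)\|_{C^{1+s}(\R^d)}<\infty$.
\item If $\alpha>2s$, then $u\in C^{1+\alpha}_{\rm loc}(\R^d\times(0,\infty))$.
\item These exponents are optimal for every obstacle. If $\alpha\le2s$ and $\gamma>s$, or if $\alpha>2s$ and $\gamma>\alpha$, then $u(\cdot,t)\notin C^{1+\gamma}(\R^d)$ for some $t>0$.
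\end{enumerate}
\end{theorem}

Optimality follows from the rate at which the solution leaves the obstacle.

\begin{theorem}[Detachment rates]\label{thm:rates}
Assume \eqref{eq:H}. Let $z_0=(x_0,t_0)$ be a free boundary point, $p=\nabla\tau(x_0)$ and $\psi=(t-\tau(x))_+$. The following hold in a neighbourhood of $z_0$.
\begin{enumerate}[\rm(a)]
\item If $\alpha<2s$ and $p\ne0$, then $c\psi^{1+s}\le u-\varphi\le C\psi^{1+s}$.
\item If $\alpha=2s$ and $\delta>0$, then $c\psi^{1+\gamma(p)+\delta}\le u-\varphi\le C\psi^{1+\gamma(p)-\delta}$, where
\[
 \gamma(p)=s+\frac1\pi\arctan\frac{\sin\pi s}{|p|^{2s}+\cos\pi s}\in(s,2s].
\]
The constants and the neighbourhood depend on $\delta$.
\item If $\alpha>2s$, then $c\psi^{1+\alpha}\le u-\varphi\le C\psi^{1+\alpha}$.
\item If $p=0$, then $(u-\varphi)(x,t_0)\le C|x-x_0|^2\big|\log|x-x_0|\big|$, for all $\alpha$ and $s$.
\end{enumerate}
\end{theorem}

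The last result has no counterpart for $\alpha=1$. In the subdiffusive range, Lipschitz continuity in time cannot be improved.

\begin{theorem}[The time derivative]\label{thm:time}
\begin{enumerate}[\rm(a)]
\item If $\alpha\ge s$ and \eqref{eq:H} holds, then $u\in C^1(\R^d\times(0,\infty))$.
\item If $\alpha<s$ and $d>2s$, there are a radial obstacle satisfying \eqref{eq:H} and $t_0>0$ such that $u(0,t)=\varphi(0)$ for $t\le t_0$, and $u(0,t)\ge\varphi(0)+c(t-t_0)$ for $t>t_0$ close to $t_0$.
\end{enumerate}
\end{theorem}

The proofs use neither blow-ups nor monotonicity formulas. We penalize the problem, as in \cite{CF,RT}, and compare all derivatives of the penalized solution with the torsion function $T$ of the linearized operator $\LL+V$. The potential $V$ is very large on the contact set, but it decreases in time. We show that this alone makes the quotient of any solution by $T$ H\"older continuous, uniformly in $V$ (Proposition~\ref{prop:quot}). In particular the normals to all level sets are H\"older continuous, which gives Theorem~\ref{thm:FB}. The use of quotients of derivatives goes back to \cite{AC}, and the reduction of oscillation follows the pattern of the elliptic boundary Harnack principles of \cite{BKK,RS}. The new step, which replaces the Harnack inequality, is a bound for the Caputo derivative of the spatial tails in terms of the oscillation itself.

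For Theorem~\ref{thm:reg}(a) we use that $\fl u$ is a subsolution for $(-\Delta)^{1-s}$, as in \cite{Sil,CF}. This is the part closest to earlier work: a corresponding estimate on time slices is derived in \cite[Section 4]{CF} from a monotonicity formula. We give a direct proof with the Poisson kernel of a half-space. Theorem~\ref{thm:time} comes from a Wiener-type test at the singular points.

\noindent\textsc{Organization of the paper. } Section~\ref{sec:pen} contains the penalization and Section~\ref{sec:quot} the estimate for quotients. Theorem~\ref{thm:FB} is proved in Section~\ref{sec:FB}, Theorems~\ref{thm:reg} and~\ref{thm:rates} in Sections~\ref{sec:reg} and~\ref{sec:rates}, and Theorem~\ref{thm:time} in Section~\ref{sec:time}. Section~\ref{sec:open} lists what remains open. An Appendix collects the facts about the fractional Laplacian that we use.

\section{Penalization and first estimates}\label{sec:pen}

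All our comparison arguments rely on the following maximum principle. It also applies if $(\LL+V)w\le0$ with $V\ge0$, and with any other initial time.

\begin{lemma}\label{lem:MP}
Let $w$ be bounded and continuous in $\R^d\times(-\infty,t_1]$, with $w\le0$ for $t\le0$. If $\LL w\le0$ in the sense of distributions in $\{w>0,\ t<t_1\}$, then $w\le0$.
\end{lemma}

\begin{proof}
Suppose that $w=2m>0$ at some point with time $t'<t_1$. Let $\chi=(1+|x|^2)^{s/2}$, so that $\fl\chi$ is bounded. Let $w_\eta$ be a mollification of $w$ that uses only past times. For $\delta$ small, and then $\eta$ small, $w_\eta-\delta\chi$ attains a maximum larger than $m$ over $\{t\le t'\}$. The maximum point lies in a compact set independent of $\eta$. Hence $w>0$ around it, and $\LL w_\eta\le0$ there. But at this point \eqref{eq:marchaud} gives $\LL(w_\eta-\delta\chi)\ge mt_1^{-\alpha}/\Gamma(1-\alpha)$. So $m\le C\delta$, which is false for small $\delta$.
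\end{proof}

\subsection{The penalized problem}

Let $M=\|f\|_{L^\infty}$. Put $\Pi(r)=Me^{-r/\veps}$ for $r\ge-1$, and continue $\Pi$ to $\R$ as a smooth, decreasing, Lipschitz function. For $\lambda\in\R$ we consider
\begin{equation}\label{eq:pen}
 \LL v_\veps^\lambda=f+\lambda+\Pi(v^\lambda_\veps),\qquad v_\veps\coloneqq v_\veps^0 .
\end{equation}
The operator $\LL$ has a fundamental solution $E\ge0$ with $\int E(x,t)\dd x=t^{\alpha-1}/\Gamma(\alpha)$; see \cite{KSZ}. Thus \eqref{eq:pen} is a Volterra equation, and Picard iteration gives a unique solution that is bounded and continuous for $t\le t_1$.

Given $x_0\in\R^d$ and $\xi=(y,a)\in\R^d\times\R$, let
\[
 X_\xi(x)=x_0+y+e^{a/\kappa}(x-x_0),\qquad f_\xi=e^{\alpha a}f\circ X_\xi .
\]
The function $\tilde v(x,t)=v_\veps^\lambda(X_\xi(x),e^at)$ solves
\begin{equation}\label{eq:flow}
 \LL\tilde v=f_\xi+e^{\alpha a}\big(\lambda+\Pi(\tilde v)\big).
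\end{equation}
Since $|\nabla^kf|\le C_k(1+|x|)^{-d-2s-k}$, the map $\xi\mapsto f_\xi$ is smooth with values in $C_{\rm b}(\R^d)$. By the implicit function theorem, $\tilde v$ depends smoothly on $(\xi,\lambda)$ in $C_{\rm b}(\R^d\times[0,t_1])$; this is the parameter trick of \cite{Ang}. In particular, $v_\veps^\lambda$ and $\partial_\lambda v_\veps^\lambda$ are smooth for $t>0$, with bounded spatial derivatives.

We will see in a moment that $v_\veps\ge0$. Let $V_\veps=-\Pi'(v_\veps)=\Pi(v_\veps)/\veps$. For bounded $g$, let $G_\veps g$ be the bounded continuous solution of $(\LL+V_\veps)w=g$. The operator $G_\veps$ preserves order, by Lemma~\ref{lem:MP}. The \emph{torsion function} is
\[
 T_\veps\coloneqq G_\veps1=\partial_\lambda v_\veps^\lambda\big|_{\lambda=0}.
\]

\begin{lemma}\label{lem:basic}
For $\lambda\ge0$ and $0<t\le t_1$ the following hold.
\begin{enumerate}[\rm(a)]
\item $0\le v_\veps\le v_\veps^\lambda\le v_\veps+C\lambda$, and $v_\veps^\lambda$ is nondecreasing in $t$. Moreover, $\partial_tv_\veps\le Ct^{\alpha-1}$ and $0\le\ca v_\veps\le2M$.
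\item $T_\veps$ is nondecreasing in $t$, $0<T_\veps\le Ct^\alpha$, and
\begin{equation}\label{eq:derivs}
 \partial_iv_\veps=G_\veps[\partial_if],\qquad t\partial_tv_\veps=G_\veps[\alpha\ca v_\veps],\qquad |\nabla v_\veps|+t\partial_tv_\veps\le CT_\veps .
\end{equation}
\item $T_\veps\le C_R\,\partial_tv_\veps$ in $B_R\times(0,t_1]$, for every $R>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the subscript $\veps$. Every inequality below follows from Lemma~\ref{lem:MP}.

(a) The right-hand side of \eqref{eq:pen} is nonnegative where $v^\lambda<0$, so $v^\lambda\ge0$. Since $\Pi$ decreases, we get $0\le v^\lambda-v\le\lambda t^\alpha/\Gamma(1+\alpha)$. Let $w=v^\lambda(\cdot,\cdot+h)-v^\lambda$ with $h>0$. Where $w<0$ we have $t>0$ and $\LL w\ge0$, so $w\ge0$. If $\lambda=0$, then $\LL w\le2M\mathbf 1_{\{-h<t<0\}}$, and therefore $w\le2M((t+h)_+^\alpha-t_+^\alpha)/\Gamma(1+\alpha)$. This gives $\partial_tv\le2Mt^{\alpha-1}/\Gamma(\alpha)$, and then $\ca v\le2M$.

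(b) Clearly $0\le T\le t^\alpha/\Gamma(1+\alpha)$, and the equation excludes a zero of $T$ with $t>0$. Since $V$ is nonincreasing in $t$, the function $T-T(\cdot,\cdot+h)$ is a subsolution for $\LL$ where it is positive. Hence $T$ is nondecreasing. The first identity in \eqref{eq:derivs} follows by differentiating \eqref{eq:pen}. For the second, note that $w=v(x,e^at)$ solves $e^{-\alpha a}\ca w+\fl w=f+\Pi(w)$, and differentiate at $a=0$. The bound in \eqref{eq:derivs} follows from these identities and (a).

(c) We have $f=K*\varphi>0$ outside $\supp\varphi$. Let $0\le b_1\in C_{\rm c}^\infty(\{f>0\})$. For small $c$ we have $\LL(ct^\alpha b_1)\le f\le\LL v$ on $\supp b_1$, and so
\begin{equation}\label{eq:fpos}
 v\ge ct^\alpha b_1 .
\end{equation}
Choose $b_1=1$ on a ball $B'$. In $B'$ we get $\ca v\ge vt^{-\alpha}/\Gamma(1-\alpha)\ge c$ and $V\le M/v\le Ct^{-\alpha}$. If $0\le b_2\in C^\infty_{\rm c}(B')$, then $(\LL+V)(t^\alpha b_2)\le C$, and \eqref{eq:derivs} gives $t\partial_tv\ge ct^\alpha b_2$. Hence there is $0\le b\in C_{\rm c}^\infty$, $b\not\equiv0$, such that $t\partial_tv\ge ct$ on $\supp b$.

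We may assume $\supp b\subset B_R$. Let $\zeta(x)\in[0,1]$ be smooth, equal to $0$ in $B_R$ and to $1$ outside $B_{2R}$. Set
\[
 \phi=t_+\,(T-C_1\zeta+C_2b),\qquad C_1=\sup T .
\]
By \eqref{eq:marchaud} and $T\le Ct^\alpha$,
\[
 (\LL+V)(t_+T)=t+\frac{\alpha}{\Gamma(1-\alpha)}\int_0^tT(x,t-\sigma)\sigma^{-\alpha}\dd\sigma\le Ct .
\]
Also $(\LL+V)(t_+\zeta)\ge-Ct$, and $(\LL+V)(t_+b)=-tK*b\le-ct$ in $B_{2R}\setminus\supp b$. For large $C_2$, therefore, $(\LL+V)\phi\le0$ in that set. For small $c$ we have $c\phi\le t\partial_tv$ on $\supp b$ and outside $B_{2R}$. Since $(\LL+V)(t\partial_tv)\ge0$, it follows that $c\phi\le t\partial_tv$ everywhere.
\end{proof}

A consequence of (b) and (c) that we use several times is
\begin{equation}\label{eq:past}
 T_\veps(x,t-\delta)\le C_R\,\delta^{-1}v_\veps(x,t)\qquad\text{for }|x|\le R,\ \delta>0 .
\end{equation}

The next lemma is a form of semiconvexity in which the error is proportional to $T_\veps$. It is the reason for choosing an exponential penalty.

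\begin{lemma}\label{lem:tangent}
\begin{enumerate}[\rm(a)]
\item For $\lambda\ge0$ and $y\in\R^d$,
\[
 v_\veps^\lambda(x+y,t)\ge\big(v_\veps+y\cdot\nabla v_\veps+(\lambda-C_0|y|^2)T_\veps\big)(x,t).
\]
In particular, $\nabla^2v_\veps\ge-C\,{\rm Id}$.
\item Let $\xi=(y,a)$ with $|\xi|\le1$, and let $R_\xi=f_\xi-f-\frac{\rm d}{{\rm d}\sigma}f_{\sigma\xi}\big|_{\sigma=0}$. Then
\[
 v_\veps(x_0+y,e^at)\ge\big(v_\veps+y\cdot\nabla v_\veps+at\,\partial_tv_\veps+G_\veps R_\xi\big)(x_0,t),
\]
and $|R_\xi|\le C|\xi|^2$ for $x_0$ in a bounded set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde v$ be as in \eqref{eq:flow}, with $a=0$ in (a) and $\lambda=0$ in (b). Let $\dot v$ be the derivative of $v_\veps(X_{\sigma\xi}(x),e^{\sigma a}t)$ at $\sigma=0$. Then $(\LL+V_\veps)\dot v=\frac{\rm d}{{\rm d}\sigma}f_{\sigma\xi}|_{\sigma=0}+\alpha a\Pi(v_\veps)$. By convexity of the exponential,
\[
 e^{\alpha a}\Pi(\tilde v)\ge\Pi(v_\veps)+\alpha a\Pi(v_\veps)-V_\veps(\tilde v-v_\veps).
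\]
Hence $(\LL+V_\veps)(\tilde v-v_\veps-\dot v)\ge\lambda+R_\xi$. We apply Lemma~\ref{lem:MP} and evaluate at $x=x_0$. If $a=0$, then $|R_\xi|\le C_0|y|^2$ for all $x_0$ and $y$.
\end{proof}

\subsection{Passing to the limit}

By Lemma~\ref{lem:basic}, the functions $v_\veps$ are uniformly Lipschitz in $x$ and in $t^\alpha$. Let $\bar v\ge0$ be a locally uniform limit along a subsequence. We have $0\le\Pi(v_\veps)\le M$, and $\Pi(v_\veps)\to0$ locally uniformly in $\{\bar v>0\}$. Lemma~\ref{lem:MP} gives $\varphi+v_\veps\le\max\varphi+\eta+Ce^{-\eta/\veps}t^\alpha$ for each $\eta>0$, so $\varphi+\bar v\le\max\varphi$. By the usual stability argument, $\varphi+\bar v$ is a bounded viscosity solution of \eqref{eq:main}. The uniqueness theorem of \cite{dTQR} shows that $\bar v=v$. Thus $v_\veps\to v$, $u\le\max\varphi$, and
\begin{equation}\label{eq:limit}
 \LL v\ge f\quad\text{in }\{t>0\},\qquad\LL v=f\quad\text{in }\Omega .
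\end{equation}
Moreover, $V_\veps\to0$ and $\nabla_{x,t}V_\veps=-V_\veps\nabla_{x,t}v_\veps/\veps\to0$ locally uniformly in $\Omega$.

Finally, let $0<t_*\le t,t'\le t_1$. The increments $v_\veps(x,t)-v_\veps(x,t-\sigma)$ are bounded by $C\sigma$, and they change by at most $C|z-z'|^\alpha$ when $z$ is replaced by $z'$. So \eqref{eq:marchaud} gives
\begin{equation}\label{eq:caputoHolder}
 |\ca v_\veps(z)-\ca v_\veps(z')|\le C_{t_*}|z-z'|^{\alpha(1-\alpha)} .
\end{equation}
In particular, $\ca v$ is continuous for $t>0$. It vanishes on $\Lambda$, because $v$ is nondecreasing in time.

\section{A H\"older estimate for quotients of solutions}\label{sec:quot}

This section is linear and independent of the obstacle problem. Its result plays the role of a boundary Harnack principle: a large potential $V$ acts as a Dirichlet condition, and nothing is assumed about the set where $V$ is large. We fix $z_0=(x_0,t_0)$ and write $Q_r=B_r(x_0)\times(t_0-r^\kappa,t_0]$.

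\begin{proposition}\label{prop:quot}
Let $V\ge0$ be bounded and continuous. Let $T$ and $w$ be bounded continuous functions, smooth for $t>0$, such that $\fl T$ is bounded and
\[
 (\LL+V)T=1,\qquad(\LL+V)w=g .
\]
Assume that $T$ is positive for $t>0$ and nondecreasing in $t$. Let $\nu,r_0\in(0,1]$ with $(2r_0)^\kappa<t_0$. Assume that $|g|\le1$, and that $|g-g(z_0)|\le r^\nu$ in $Q_r$ for $r\le r_0$. Then
\[
 \Big|\frac wT-\frac wT(z_0)\Big|\le C\Big(\frac r{r_0}\Big)^\beta\quad\text{in }Q_r,\qquad 0<r\le r_0,
\]
where $C$ and $\beta>0$ depend only on $d,s,\alpha,\nu$.
\end{proposition}

In the rest of this section all constants depend only on $d,s,\alpha,\nu$, and we take $x_0=0$.

\subsection{Separating the long jumps}

Fix a smooth, even, convex, positive function $\mathfrak m$ with $\mathfrak m(\varrho)=|\varrho|$ for $|\varrho|\ge1$. Define
\[
 k_r(y)=C_{d,s}\big(r\,\mathfrak m(|y|/r)\big)^{-d-2s}.
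\]
Then $k_r\le K$, with equality outside $B_r$. The kernel $k_r$ is nonincreasing in $r$ and comparable to $(r+|y|)^{-d-2s}$. Let $A_r$ be the operator obtained from $\fl$ by replacing $K$ with $K-k_r$, and let $\lambda_r=\int k_r=cr^{-2s}$. We set
\begin{equation}\label{eq:J}
 J_rh\coloneqq(\LL+V)h+k_r*h=\ca h+A_rh+(\lambda_r+V)h .
\end{equation}
The first expression shows that $J_rw=g+k_r*w$ and $J_rT=1+k_r*T$ for $t>0$. The second shows that $J_r$ has range $r$ in space and satisfies the minimum principle.

Let $N_r=J_rT(z_0)\ge1$, which is nonincreasing in $r$. We claim that
\begin{equation}\label{eq:locbd}
 J_rT\le CN_r\quad\text{and}\quad T\le Cr^{2s}N_r\qquad\text{for }|x|\le4r,\ t\le t_0 .
\end{equation}
The first bound holds because $T$ is monotone in time and $k_r(\cdot-x)\le Ck_r$. For the second, monotonicity gives $\fl T\le1$. Hence $T\le P_r^s*T+Cr^{2s}$ by \eqref{eq:CS}, and $P^s_r\le Cr^{2s}k_r$.

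We measure the oscillation of $w/T$ together with that of the tails. Let $I(r)$ be the smallest closed interval containing the values of $w/T$ in $Q_{2r}\cap\{t>0\}$ and those of $J_rw/J_rT$ in $Q_r\cap\{t>0\}$. Since $|w|\le T$, we have $I(r)\subset[-1,1]$. If $r'\le r$, then $J_{r'}-J_r$ is the convolution with a nonnegative kernel supported in $B_r$. Therefore
\begin{equation}\label{eq:nested}
 \frac{J_{r'}w}{J_{r'}T}\in I(r)\quad\text{in }Q_r\cap\{t>0\},\qquad\text{and}\qquad I(r')\subset I(r).
\end{equation}

\subsection{Reduction of the oscillation}

Let $\beta_0=\frac12\min\{1,2s,\kappa(1-\alpha),\nu\}$.

\begin{lemma}\label{lem:step}
There are $\theta,c_0\in(0,1)$ with the following property. Let $r\le r_0$ and $\omega\ge r^{\beta_0}$, and assume that $|I(R)|\le\omega(R/r)^{\beta_0}$ for all $R\ge r$. Then $|I(\theta r)|\le(1-c_0)\omega$.
\end{lemma}

\begin{proof}
Choose $m$ with $I(r)\subset[m,m+\omega]$. Let $h$ be either of the functions $w-mT$ and $(m+\omega)T-w$. Then $h\ge0$ in $Q_{2r}$. With $\omega_R=2\omega\max\{1,R/r\}^{\beta_0}$, \eqref{eq:nested} gives, for all $0<R'\le R$,
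\begin{equation}\label{eq:hbounds}
 |h|\le\omega_RT\quad\text{in }Q_{2R},\qquad|J_{R'}h|\le\omega_RJ_{R'}T\quad\text{in }Q_R .
\end{equation}

\noindent\emph{Step 1: the tails are H\"older continuous at the size of the oscillation.} We claim that, for $\rho\le r$ and $\eta\le1$,
\begin{equation}\label{eq:tails}
 |J_\rho h-J_\rho h(z_0)|\le C\eta^{\beta_0}\omega N_\rho\qquad\text{in }Q_{\eta\rho}.
\end{equation}
We have $k_\rho=\sum_R\psi_R$, where $R=2^i\rho$, $i\ge0$, and $\psi_R=k_R-k_{2R}\ge0$ is supported in $\overline{B_{2R}}$. Let $j_R=\psi_R*h$. By \eqref{eq:locbd} and \eqref{eq:hbounds},
\begin{equation}\label{eq:jx}
 |\nabla j_R|\le CR^{-1}\omega_RN_R\qquad\text{in }Q_R .
\end{equation}

To treat the time variable, note that $(A_R+\lambda_R)\psi_R$ is supported in $\overline{B_{3R}}$ and bounded by $CR^{-d-4s}$. We integrate \eqref{eq:J} for $T$ against $\psi_R$, at any time $t\le t_0$. Since $\ca T\ge0$, \eqref{eq:locbd} gives
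\begin{equation}\label{eq:VT}
 \int\psi_RVT\le\int\psi_RJ_RT-\int T\,(A_R+\lambda_R)\psi_R\le CR^{-2s}N_R .
\end{equation}
This is the only information on $V$ that we need. Doing the same for $h$, we get
\[
 \ca j_R(0,t)=\int\psi_RJ_Rh-\int\psi_RVh-\int h\,(A_R+\lambda_R)\psi_R .
\]
We apply \eqref{eq:hbounds} in the cylinder of radius $2\max\{R,(t_0-t)^{1/\kappa}\}$, and then \eqref{eq:locbd} and \eqref{eq:VT}. The result is
\[
 |\ca j_R(0,t)|\le CR^{-2s}\omega_RN_R\Big(1+\frac{t_0-t}{R^\kappa}\Big)^{\beta_0/\kappa}\qquad\text{for all }t\le t_0 .
\]
The function $j_R(0,\cdot)$ vanishes for $t\le0$, so it is the convolution in time of $\ca j_R(0,\cdot)$ with $t_+^{\alpha-1}/\Gamma(\alpha)$. Since $\beta_0/\kappa<1-\alpha$, for $0<\delta\le R^\kappa$ we obtain
\begin{align*}
 |j_R(0,t_0)-j_R(0,t_0-\delta)|&\le CR^{-2s}\omega_RN_R\int_0^\infty\big|\sigma^{\alpha-1}-(\sigma-\delta)_+^{\alpha-1}\big|\Big(1+\frac\sigma\delta\Big)^{\beta_0/\kappa}\dd\sigma\\
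 &\le CR^{-2s}\omega_RN_R\,\delta^\alpha .
\end{align*}
Together with \eqref{eq:jx}, this shows that $|j_R-j_R(z_0)|\le C\omega_RN_R(\eta\rho/R)^{\min\{1,2s\}}$ in $Q_{\eta\rho}$. We sum over $R$, using $N_R\le N_\rho$ and $\omega_R\le2\omega(R/\rho)^{\beta_0}$. We also have $|g-g(z_0)|\le(\eta\rho)^\nu\le\eta^{\beta_0}\omega$ in $Q_{\eta\rho}$. Since $J_\rho h=\pm g+\text{constant}+\sum_Rj_R$ there, \eqref{eq:tails} follows.

\smallskip
\noindent\emph{Step 2: a lower bound for $h$.} Let $\rho=r/L$, with $L\ge1$ to be chosen. The two values of $J_\rho h(z_0)$ add up to $\omega N_\rho$. We keep the function $h$ for which $J_\rho h(z_0)\ge\omega N_\rho/2$. By \eqref{eq:tails} we can fix $\eta$, independent of $L$, so that
\begin{equation}\label{eq:source}
 J_\rho h\ge\omega N_\rho/4\qquad\text{in }Q_{\eta\rho}.
\end{equation}
Let $(x,t)\in Q_{\eta\rho}$. The negative part $h_-$ vanishes in $Q_{2r}$, so $h_-(x,t-\sigma)=0$ for $\sigma\le(2^\kappa-1)r^\kappa$. For larger $\sigma$, \eqref{eq:locbd} and \eqref{eq:hbounds} give $h_-(x,t-\sigma)\le C\omega(\sigma/r^\kappa)^{\beta_0/\kappa}\rho^{2s}N_\rho$. Since $\beta_0/\kappa<\alpha$, it follows that $J_\rho h_-\ge-CL^{-2s}\omega N_\rho$. We fix $L$ so that
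\[
 J_\rho h_+=J_\rho h+J_\rho h_-\ge\omega N_\rho/8\qquad\text{in }Q_{\eta\rho}.
\]

Let $\zeta\in[0,1]$ be a rescaled cutoff on $\{t\le t_0\}$, equal to $0$ in $Q_{\eta\rho/2}$ and to $1$ outside $Q_{\eta\rho}$. Then $J_\rho\zeta\ge-C(\eta\rho)^{-2s}$, because $(\lambda_\rho+V)\zeta\ge0$. Let $\phi=T-C_1\rho^{2s}N_\rho\zeta$, where $C_1$ is the constant in \eqref{eq:locbd}. Then $J_\rho\phi\le CN_\rho$ in $Q_{\eta\rho}$, and $\phi\le0$ in $(B_{2\rho}\times(-\infty,t_0])\setminus Q_{\eta\rho}$. For small $c$ we have $J_\rho(h_+-c\omega\phi)\ge0$ in $Q_{\eta\rho}$. By \eqref{eq:J}, this excludes a negative minimum of $h_+-c\omega\phi$ in $B_{2\rho}\times(-\infty,t_0]$. Hence
\[
 h\ge c\,\omega T\qquad\text{in }Q_{\eta\rho/2}.
\]

\noindent\emph{Step 3: a lower bound for the new tail.} Let $r'=\eta\rho/4=\theta r$. Since $h\ge0$ in $Q_{2\rho}$, \eqref{eq:source} gives $J_{r'}h\ge J_\rho h\ge\omega N_\rho/4$ in $Q_{r'}$. On the other hand, $J_{r'}T\le CN_{r'}\le CN_\rho$ there, because $k_{r'}\le Ck_\rho$. Thus $J_{r'}h\ge c\omega J_{r'}T$ in $Q_{r'}$. Together with Step 2, this shows that $I(r')$ is contained in $[m+c_0\omega,m+\omega]$ or in $[m,m+\omega-c_0\omega]$.
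\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quot}]
Choose $\beta\le\beta_0$ with $\theta^\beta\ge1-c_0$, and let $\omega(r)=2\theta^{-\beta}(r/r_0)^\beta$. The inequality $|I(r)|\le\omega(r)$ is trivial for $r\ge\theta r_0$. If $r\le r_0$ and it holds for all radii $R\ge r$, then it holds for the radius $\theta r$, by Lemma~\ref{lem:step}. By induction it holds for every $r>0$.
\end{proof}

\section{Regularity of the free boundary}\label{sec:FB}

We apply Proposition~\ref{prop:quot} with $V=V_\veps$ and $T=T_\veps$ to the derivatives in \eqref{eq:derivs}. Their right-hand sides are bounded and, by \eqref{eq:caputoHolder}, locally H\"older continuous for $t>0$, uniformly in $\veps$. To compare two points we centre the cylinders at the later one. It follows that
\begin{equation}\label{eq:quotients}
 \frac{\nabla v_\veps}{T_\veps},\qquad\frac{t\partial_tv_\veps}{T_\veps},\qquad p_\veps\coloneqq-\frac{\nabla v_\veps}{\partial_tv_\veps}\qquad\text{are bounded in }C^\beta_{\rm loc}(\R^d\times(0,\infty))
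\end{equation}
for some $\beta=\beta(d,s,\alpha)>0$. For the third quotient we have used Lemma~\ref{lem:basic}(c). Along a subsequence, $p_\veps$ converges locally uniformly to a field $\mathbf p\in C^\beta_{\rm loc}$.

\begin{proof}[Proof of Theorem~\ref{thm:FB}]
Let $\tau(x)=\sup\{t\ge0:v(x,t)=0\}$. Since $v$ is continuous and nondecreasing in time, $\Omega=\{t>\tau(x)\}$. By Lemma~\ref{lem:basic}, $|\nabla v_\veps|\le L\partial_tv_\veps$ in $B_R\times(0,t_1]$, with $L$ depending on $R$ and $t_1$. Hence $\min\{\tau,t_1\}$ is $L$-Lipschitz in $B_R$. By \eqref{eq:fpos}, $\tau=0$ outside $\supp\varphi$. Thus
\begin{equation}\label{eq:Lip}
 \min\{\tau,t_1\}\text{ is Lipschitz in }\R^d\text{ for every }t_1,\qquad\Lambda\subset\supp\varphi\times(0,\infty).
\end{equation}
In particular, $\tau$ is continuous with values in $[0,\infty]$.

Let $x_0\in U$, $t_0=\tau(x_0)$ and $p=\mathbf p(x_0,t_0)$. Let $y$ be small. By \eqref{eq:quotients}, for a large constant $C_1$ and small $\veps$, the function $v_\veps$ is nondecreasing in the two directions $(\pm y,\pm p\cdot y+C_1|y|^{1+\beta})$ in the ball of radius $(3+|p|)|y|$ around $(x_0,t_0)$. The same is true of $v$. For $t>t_0$ close to $t_0$ we get
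\[
 v(x_0+y,t+p\cdot y+C_1|y|^{1+\beta})\ge v(x_0,t)>0,\qquad v(x_0+y,t_0+p\cdot y-C_1|y|^{1+\beta})\le v(x_0,t_0)=0 .
\]
Therefore $|\tau(x_0+y)-t_0-p\cdot y|\le C_1|y|^{1+\beta}$. So $\nabla\tau(x)=\mathbf p(x,\tau(x))$, and $\tau\in C^{1,\beta}_{\rm loc}(U)$.

Next we use Lemma~\ref{lem:tangent}(b) at $(x_0,t)$ with $at=p_\veps(x_0,t)\cdot y+C_2|y|^2$. If $C_2$ is large and $y$ is small, Lemma~\ref{lem:basic}(c) gives
\[
 y\cdot\nabla v_\veps+at\,\partial_tv_\veps+G_\veps R_\xi\ge C_2|y|^2\partial_tv_\veps-C|y|^2T_\veps\ge0 .
\]
Hence $v_\veps(x_0+y,e^at)\ge v_\veps(x_0,t)$. Letting $\veps\to0$ and then $t\downarrow t_0$, we obtain
\begin{equation}\label{eq:semiconcave}
 \tau(x_0+y)\le\tau(x_0)+\nabla\tau(x_0)\cdot y+B|y|^2
\end{equation}
for small $y$, with $B$ locally uniform. This is the semiconcavity.

The coarea formula, applied on $\{\nabla\tau=0\}$, gives the assertion on $\mathcal H^{d-1}$. It also settles the case $d=1$. For $d=2$ we use that the critical values of a difference of convex functions on $\R^2$ form a null set \cite{PZ}.
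\end{proof}

We also need the limit of the torsion functions. Let $\chi\in C_{\rm c}^\infty(\Omega)$. The function $(\LL+V_\veps)\chi$ is bounded and Lipschitz, uniformly in $\veps$. By Proposition~\ref{prop:quot}, $\chi/T_\veps$ is uniformly H\"older continuous. Since $T_\veps$ is bounded, it is then locally H\"older continuous in $\Omega$, uniformly in $\veps$. Along a subsequence, $T_\veps\to T$ locally uniformly in $\Omega$, and we set $T=0$ outside $\Omega$. By \eqref{eq:quotients} and Lemma~\ref{lem:basic}, $v\in C^1(\Omega)$, $T$ is nondecreasing in time, and
\begin{equation}\label{eq:T}
 |\nabla v|+t\partial_tv\le CT\quad\text{in }\Omega,\qquad T\le C_R\,\partial_tv\quad\text{in }\Omega\cap\{|x|<R\}.
\end{equation}
Finally, \eqref{eq:past} and \eqref{eq:Lip} show that, for each $\delta>0$,
\begin{equation}\label{eq:Tzero}
 T_\veps(x,t-\delta)\to0\quad\text{uniformly for }(x,t)\notin\Omega,\ t\le t_1 .
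\end{equation}

\section{Optimal regularity of the solution}\label{sec:reg}

We first estimate the growth of $v$ away from the contact set, and then transfer this information to all points with the maximum principle.

\subsection{Growth in space}

Fix $t\in(0,t_1]$ and let $W=\fl u(\cdot,t)$. It is the weak-$*$ limit in $L^\infty(\R^d)$ of the functions
\[
 W_\veps=\fl v_\veps-f=\Pi(v_\veps)-\ca v_\veps .
\]
Hence $|W|\le2M$, $W\ge-\ca v$ in $\R^d$, and $W\le0$ in $\Omega_t$. The kernels $P^\sigma_r$ below are defined in the Appendix.

\begin{lemma}\label{lem:WtoV}
Let $x_0\in\Lambda_t$. Then $f(x_0)<0$ and, for $r\le1$,
\[
 \sup_{B_r(x_0)}v(\cdot,t)\le C\int_0^r\rho^{2s-1}\big(P^{1-s}_\rho*W(x_0)\big)_+\dd\rho+Cr^2 .
\]
\end{lemma}

\begin{proof}
Let $F(r)=r^{-2s}P_r^s*v(x_0,t)=c\int v(x_0+y,t)(|y|^2+r^2)^{-\frac{d+2s}2}\dd y$, which is positive and decreasing. We apply \eqref{eq:CS} to $v$, with $v(x_0,t)=0$ and $\fl v=W+f$. Since $P_\rho^{1-s}*f-f=O(\rho^{2-2s})$, we get
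\[
 F(r)=-\frac{c_s}{2s}f(x_0)-c_sr^{-2s}\int_0^r\rho^{2s-1}P_\rho^{1-s}*W(x_0)\dd\rho+O(r^{2-2s}).
\]
Now $W\ge-\ca v(\cdot,t)$, and the latter function is bounded, continuous, and zero at $x_0$. Hence $0<F(0^+)\le-\frac{c_s}{2s}f(x_0)$. Subtracting,
\[
 cr^{-d-2s}\int_{B_{2r}(x_0)}v\le F(0^+)-F(r)\le c_sr^{-2s}\int_0^r\rho^{2s-1}P^{1-s}_\rho*W(x_0)\dd\rho+Cr^{2-2s}.
\]
Finally, $v\ge0$ and $\Delta v\ge-C$, so $\sup_{B_r(x_0)}v\le Cr^{-d}\int_{B_{2r}(x_0)}v+Cr^2$.
\end{proof}

\begin{lemma}\label{lem:W}
If $x_0\in\overline{\Omega_t}$, then $W(x)\le C|x-x_0|^{1-s}$ for almost every $x\in\R^d$. The constant does not depend on $x_0$ or on $t\le t_1$.
\end{lemma}

\begin{proof}
It is enough to treat $x_0\in\Omega_t$. We translate so that $x_0=0$.

\smallskip
\noindent\emph{Step 1: $W$ is almost nonpositive in a half-space.} Write $\nabla v_\veps(0,t)=|\nabla v_\veps(0,t)|\mathbf e_\veps$, with unit vectors $\mathbf e_\veps\to\mathbf e$ along a subsequence. Let $R\le1$, and let $g\ge0$ be smooth with compact support in $\{y\cdot\mathbf e>0\}\cap B_{3R}$. We claim that
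\begin{equation}\label{eq:half}
 \int gW\le CR^2\big(\|g\|_{L^1}+\|\fl g\|_{L^1}\big).
\end{equation}
Take $\lambda=9C_0R^2$. For small $\veps$, Lemma~\ref{lem:tangent}(a) gives $v_\veps^\lambda(\cdot,t)\ge v_\veps(0,t)\ge v(0,t)/2>0$ on $\supp g$. Since $\ca v_\veps^\lambda\ge0$, we have $\fl v_\veps^\lambda\le f+\lambda+o(1)$ there. Therefore, by Lemma~\ref{lem:basic}(a),
\[
 \int gW_\veps=\int g\big(\fl v^\lambda_\veps-f\big)+\int(v_\veps-v_\veps^\lambda)\fl g\le(\lambda+o(1))\|g\|_{L^1}+C\lambda\|\fl g\|_{L^1}.
\]

\noindent\emph{Step 2: the Poisson kernel.} We have $(-\Delta)^{1-s}W_\veps=-\Delta(\varphi+v_\veps)\le C$. Let $r\le1/3$ and $\delta(y)=y\cdot\mathbf e-2r$. We apply Lemma~\ref{lem:Poisson} in the half-space $\{\delta<0\}$ and let $\veps\to0$. For almost every $x\in B_r$,
\[
 W(x)\le\int_{\{\delta>0\}}P(x,y)W(y)\dd y+Cr^{1-s},\qquad P(x,y)=c\,\frac{|\delta(x)|^{1-s}}{\delta(y)^{1-s}|x-y|^d}.
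\]
Here $|\delta(x)|\le3r$, $|y|\ge2r$, and $|x-y|$ is comparable to $|y|$.

Let $\chi\ge0$ be smooth and supported in $[1/2,2]$, with $\sum_{i\in\mathbb Z}\chi(2^i\cdot)=1$. For dyadic $R$ and $h$ put
\[
 g_{R,h}(y)=P(x,y)\,\chi(|y|/R)\,\chi(\delta(y)/h).
\]
This function vanishes unless $R\ge r$ and $h\le4R$. Its support has measure at most $CR^{d-1}h$, and $|g_{R,h}|+h^2|\nabla^2g_{R,h}|\le C(r/h)^{1-s}R^{-d}$. By \eqref{eq:interp},
\[
 \|g_{R,h}\|_{L^1}+h^{2s}\|\fl g_{R,h}\|_{L^1}\le C(r/R)^{1-s}(h/R)^s .
\]
The terms with $R>1$ contribute at most $Cr^{1-s}$. Let $m(R)=\|W_+\|_{L^\infty(B_R)}$. For $R\le1$, \eqref{eq:half} gives
\[
 \sum_h\int g_{R,h}W\le C\frac{r^{1-s}}{R}\sum_hh^s\min\{m(2R),R^2h^{-2s}\}\le Cr^{1-s}m(2R)^{1/2}.
\]
We have proved that
\[
 m(r)\le Cr^{1-s}\Big(1+\sum_{r\le R\le1}m(2R)^{1/2}\Big),
\]
where $R$ is dyadic. Since $m$ is bounded, this gives first $m(r)\le Cr^{1-s}|\log r|$. The sum is then bounded independently of $r$, and so $m(r)\le Cr^{1-s}$.
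\end{proof}

At a point $x_0\in\partial\Omega_t$, Lemma~\ref{lem:W} gives $P^{1-s}_\rho*W(x_0)\le C\rho^{1-s}$. By Lemma~\ref{lem:WtoV}, we conclude that
\begin{equation}\label{eq:growth}
 v(x,t)\le C\dist(x,\Lambda_t)^{1+s}\qquad\text{for }x\in\R^d,\ 0<t\le t_1 .
\end{equation}

\subsection{Growth in the supercritical range}

From now on $\psi=(t-\tau(x))_+$. By \eqref{eq:Lip}, $\psi$ is bounded and Lipschitz for $t\le t_1$.

\begin{lemma}\label{lem:super}
If $\alpha>2s$, then $T\le C\psi^\alpha$ in $\R^d\times(0,t_1]$.
\end{lemma}

\begin{proof}
Let $b=\min\{\psi,\rho\}^\alpha$. Where $0<\psi<\rho$ we have $\ca b=\Gamma(1+\alpha)$, while
\[
 |\fl b|\le C\int\min\{|y|,\rho\}^\alpha K(y)\dd y\le C\rho^{\alpha-2s}.
\]
We fix $\rho$ so small that $\LL b\ge\Gamma(1+\alpha)/2$ there. Given $\delta,\eta>0$, let $w=T_\veps(x,t-\delta)-C_1b-\eta$. If $C_1$ is large and $\veps$ is small, \eqref{eq:Tzero} shows that $w>0$ only where $0<\psi<\rho$. There $\LL w\le1-C_1\LL b\le0$. So $w\le0$, and we let $\veps\to0$ and then $\delta,\eta\to0$.
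\end{proof}

\subsection{From growth to regularity}

\begin{proof}[Proof of Theorem~\ref{thm:reg}(a) and (b)]
For $\xi=(y,a)$ with $|\xi|\le1$, let $v_\xi(x,t)=e^{-\alpha a}v(X_\xi(x),e^at)$. By \eqref{eq:limit}, $\LL v_\xi\ge f\circ X_\xi$, with equality in $\{v_\xi>0\}$. Put $D=v_\xi+v_{-\xi}-2v$. Then $\LL D\le C|\xi|^2$ where $v_\xi$ and $v_{-\xi}$ are both positive, and $\LL D\ge-C|\xi|^2$ where $v>0$. Since $D\ge0$ where $v=0$, Lemma~\ref{lem:MP} gives $D\ge-C|\xi|^2t^\alpha$.

Suppose that, for some $\gamma\in(0,1)$,
\begin{equation}\label{eq:bdry}
 D\le C_1|\xi|^{1+\gamma}\qquad\text{wherever }v_\xi=0\text{ or }v_{-\xi}=0 .
\end{equation}
Then Lemma~\ref{lem:MP}, applied to $D-C_1|\xi|^{1+\gamma}-C|\xi|^2t_+^\alpha$, shows that $|D|\le C|\xi|^{1+\gamma}$ everywhere.

If $a=0$, then \eqref{eq:bdry} holds with $\gamma=s$, by \eqref{eq:growth}. A bounded function whose second differences are $O(|y|^{1+s})$ belongs to $C^{1+s}$. This proves (a).

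Now let $\alpha>2s$, and let $x_0$ range in a bounded set. Suppose that $v_{-\xi}(x,t)=0$ with $t>0$. By \eqref{eq:Lip}, $|x|\le C$, and $\psi\le C|\xi|$ along the path $(X_{\sigma\xi}(x),e^{\sigma a}t)$, $|\sigma|\le1$. By \eqref{eq:T} and Lemma~\ref{lem:super}, the derivative of $v$ along this path is at most $C|\xi|^{1+\alpha}$. The case $v_\xi(x,t)=0$ is symmetric. So \eqref{eq:bdry} holds with $\gamma=\alpha$. At $x=x_0$, the quantity $t^{-\alpha}D$ is the second difference of $t^{-\alpha}v$ in the variables $(x,\log t)$, with the arbitrary increment $\xi$. This proves (b).
\end{proof}

\section{Detachment rates and optimality}\label{sec:rates}

By \eqref{eq:T}, near the free boundary $v(x,t)$ is comparable to $\int_{\tau(x)}^tT(x,\sigma)\dd\sigma$. It is therefore enough to estimate $T$, which we do with barriers.

\begin{lemma}\label{lem:barrier}
Let $z_0=(x_0,t_0)$ be a free boundary point, let $Q\subset\{t>0\}$ be a ball centred at $z_0$, and let $t_2\ge t_0$. Let $b\ge0$ be bounded and continuous in $\{t<t_2\}$. The following hold, with all sets restricted to $\{t<t_2\}$.
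\begin{enumerate}[\rm(a)]
\item If $\LL b\ge c>0$ in $Q\cap\Omega$, then $T\le Cb$ near $z_0$.
\item If $b=0$ in $Q\setminus\Omega$ and $\LL b\le C$ in $Q\cap\{b>0\}$, then $T\ge cb$ near $z_0$.
\end{enumerate}
The conclusions depend on $b$ only through $\|b\|_{L^\infty}$ and the constants in the hypotheses.
\end{lemma}

\begin{proof}
Let $\zeta\in[0,1]$ be smooth, equal to $0$ near $z_0$ and to $1$ outside a compact subset of $Q$. Then $\LL\zeta$ is bounded. Let $\delta,\eta>0$. We apply Lemma~\ref{lem:MP} for $t\le t_2-\delta$ and small $\veps$.

For (a) we take $T_\veps(x,t-\delta)-C_1\zeta-C_2b-\eta$, with $C_1=\sup_\veps\|T_\veps\|_{L^\infty}$. By \eqref{eq:Tzero}, this function is positive only in $Q\cap\Omega$. It is a subsolution there if $C_2$ is large.

For (b) we take $c_1(b-\|b\|_{L^\infty}\zeta-\eta)-T_\veps$. It is positive only in a compact subset of $Q\cap\{b>0\}\subset\Omega$. There $\LL T_\veps=1-V_\veps T_\veps\ge1/2$, so it is a subsolution if $c_1$ is small.

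In both cases we let $\veps\to0$ and then $\delta,\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rates}]
(a) Since $p\ne0$, we have $\dist(x,\Lambda_t)\le C\psi$ near $z_0$, and the upper bound follows from \eqref{eq:growth}. For the lower bound let
\[
 \phi=\big(t-t_0-p\cdot(x-x_0)-B|x-x_0|^2\big)_+ .
\]
By \eqref{eq:semiconcave}, $\phi$ vanishes outside $\Omega$ near $z_0$. Fix $\gamma$ with $s<\gamma<\min\{2s,3s-\alpha\}$, and let $b=\phi^s+\phi^\gamma$. In $\{\phi>0\}$, the function $\fl\phi^s$ is constant by \eqref{eq:Getoor}, and $\ca b\le C\phi^{s-\alpha}$. Moreover,
\[
 \frac{\phi(x+\phi y,t)}{\phi}=\big(1+\nabla\phi\cdot y-B\phi|y|^2\big)_+,\qquad\text{where }\phi=\phi(x,t).
\]
By dominated convergence and \eqref{eq:power}, $\phi^{2s-\gamma}\fl\phi^\gamma\to|p|^{2s}\Xi(\gamma)<0$ as $z\to z_0$. Since $\gamma-2s<\min\{0,s-\alpha\}$, this term dominates the others, and $\LL b\le0$ in $\{b>0\}$ near $z_0$. Lemma~\ref{lem:barrier}(b) gives $T(x_0,t)\ge c(t-t_0)_+^s$. The argument is uniform for free boundary points close to $z_0$, so $T\ge c\psi^s$.

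(b) Here $2s=\alpha<1$. Let $0<\gamma<2s$. As $z\to z_0$ in $\Omega$, we have $\psi(x+\psi y,t)/\psi\to(1-p\cdot y)_+$, because $\tau$ is $C^1$ near $x_0$. These functions are uniformly Lipschitz, so dominated convergence applies. By \eqref{eq:power} and the reflection formula for $\Gamma$,
\[
 \psi^{2s-\gamma}\LL\psi^\gamma\to\frac{\Gamma(1+\gamma)\Gamma(2s-\gamma)}{\pi}\Big(\sin\pi(2s-\gamma)+|p|^{2s}\sin\pi(s-\gamma)\Big).
\]
With $\vartheta=\pi(\gamma-s)$, the last factor equals $\sin\pi s\cos\vartheta-(|p|^{2s}+\cos\pi s)\sin\vartheta$. It is positive for $\gamma<\gamma(p)$ and negative for $\gamma>\gamma(p)$. Thus Lemma~\ref{lem:barrier} gives $T\le C\psi^\gamma$ for $\gamma<\gamma(p)$, and $T\ge c\psi^\gamma$ for $\gamma(p)<\gamma<2s$. If $p=0$, then $\gamma(p)=2s$. In this case we take $\gamma\in(2s,1)$, for which $\LL\psi^\gamma$ is bounded, and Lemma~\ref{lem:barrier}(b) applies again.

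(c) The upper bound is Lemma~\ref{lem:super}. Since $\alpha>2s$, the function $\LL\psi^\alpha$ is bounded, and Lemma~\ref{lem:barrier}(b) gives the lower bound.

(d) Write $W(t)=\fl u(\cdot,t)$. With a dyadic partition of unity, decompose $P_\rho^{1-s}(\cdot-x_0)=\sum_Rg_R$, where $R=2^i\rho$, $i\ge0$. Here $g_R\ge0$ is supported in $B_{2R}(x_0)$ and, by \eqref{eq:interp},
\[
 \|g_R\|_{L^1}+R^{2s}\|\fl g_R\|_{L^1}\le C(\rho/R)^{2-2s}.
\]
For $R$ below a fixed small radius, \eqref{eq:semiconcave} with $p=0$ shows that $B_{2R}(x_0)\subset\Omega_t$ at the time $t=t_0+5BR^2$. So $W(t)\le0$ in this ball, and
\[
 \int g_RW(t_0)\le\int\big(v(\cdot,t_0)-v(\cdot,t)\big)\fl g_R\le CR^2\|\fl g_R\|_{L^1}\le C\rho^{2-2s}.
\]
The larger radii contribute $C\rho^{2-2s}$ in total. Hence $P_\rho^{1-s}*W(t_0)(x_0)\le C\rho^{2-2s}|\log\rho|$ for small $\rho$, and Lemma~\ref{lem:WtoV} concludes the proof.
\end{proof}

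\begin{proof}[Proof of Theorem~\ref{thm:reg}(c)]
Since $u\le\max\varphi$, we have $\tau=\infty$ at a maximum point of $\varphi$, whereas $\tau=0$ outside $\supp\varphi$. Following a segment between two such points, we see that $|\nabla\tau|$ is unbounded in $U$. So there are regular points, with $|p|$ as large as we wish. Note that $\gamma(p)\to s$ as $|p|\to\infty$.

At a regular point, $v(\cdot,t_0)$ vanishes together with its gradient, and $\psi(x_0-hp,t_0)\ge ch$ for small $h>0$. The lower bounds in Theorem~\ref{thm:rates} then exclude the exponents in the statement.
\end{proof}

\section{Continuity and jumps of the time derivative}\label{sec:time}

\subsection{Continuity for $\alpha\ge s$}

At a singular point the solution grows at most almost quadratically in space. We show that the memory then acts on $T$ as an absorption term, which is too strong for $T$ to stay positive when $\alpha\ge s$.

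\begin{proof}[Proof of Theorem~\ref{thm:time}(a)]
By \eqref{eq:T}, it is enough to show that $T(z)\to0$ as $z$ tends to a free boundary point $z_0=(x_0,t_0)$. By \eqref{eq:past}, $\limsup_{z\to z_0}T(z)\le Cv(x_0,t_0+h)/h$ for every small $h>0$. So we need
\[
 \liminf_{h\downarrow0}\frac{v(x_0,t_0+h)}h=0 .
\]
At regular points this follows from \eqref{eq:growth}, because $\dist(x_0,\Lambda_{t_0+h})\le Ch$.

Let $z_0$ be singular, and suppose that $v(x_0,t_0+h)\ge J h$ for some $J>0$ and all small $h$. We work at the time $t=t_0+h$, with $\veps$ small depending on $h$. The constants below may depend on $J$, but not on $h$. By \eqref{eq:derivs} and the monotonicity of $T_\veps$, we have $T_\veps(x_0,t)\ge c$.

Since $-\fl T_\veps\ge\ca T_\veps-1$, identity \eqref{eq:CS} gives
\begin{equation}\label{eq:Wiener}
 P_r^s*T_\veps(x_0)\ge T_\veps(x_0)-Cr^{2s}+c_s\int_0^r\rho^{2s-1}P^{1-s}_\rho*\ca T_\veps(x_0)\dd\rho .
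\end{equation}
The last term is nonnegative, so $P_r^s*T_\veps(x_0)\ge c$ for small $r$. We have $P_r^s\le Cr^{-d}$, and the mass of $P_r^s$ outside $B_{Lr}$ is at most $CL^{-2s}$. Fixing a large $L$, we find $\rho_0>0$, independent of $h$, such that
\begin{equation}\label{eq:mean}
 \rho^{-d}\int_{B_\rho(x_0)}T_\veps\ge c\qquad\text{for }\rho\le\rho_0 .
\end{equation}

Next let $y\in B_1(x_0)$, and use \eqref{eq:past} with $\delta=2C_Rv_\veps(y,t)/T_\veps(y,t)$. It gives $T_\veps(y,t-\sigma)\le T_\veps(y,t)/2$ for all $\sigma\ge\delta$. By \eqref{eq:marchaud},
\[
 \ca T_\veps\ge c\,\delta^{-\alpha}T_\veps=c\,T_\veps^{1+\alpha}v_\veps^{-\alpha}\qquad\text{at }(y,t).
\]
For $\sqrt h\le\rho\le\rho_0$, Theorem~\ref{thm:rates}(d) and the Lipschitz bound in time give $v_\veps(\cdot,t)\le C\rho^2|\log\rho|$ in $B_\rho(x_0)$, after reducing $\rho_0$ if necessary. We also have $P_\rho^{1-s}\ge c\rho^{-d}$ in $B_\rho$. By \eqref{eq:mean} and Jensen's inequality, therefore,
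\[
 P_\rho^{1-s}*\ca T_\veps(x_0)\ge c\big(\rho^2|\log\rho|\big)^{-\alpha}.
\]
We insert this in \eqref{eq:Wiener} with $r=\rho_0$. Since $T_\veps$ is bounded,
\[
 \int_{\sqrt h}^{\rho_0}\frac{\rho^{2(s-\alpha)}}{|\log\rho|^\alpha}\frac{{\rm d}\rho}\rho\le C .
\]
As $h\to0$ the integral diverges, because $s\le\alpha<1$. This is a contradiction.
\end{proof}

\subsection{A jump for $\alpha<s$}

We first construct a component of the contact set that disappears inside a paraboloid. We then show that, for $\alpha<s$, the paraboloid is too thin to force $T$ to vanish at its vertex.

\begin{proof}[Proof of Theorem~\ref{thm:time}(b)]
\emph{Step 1: the obstacle.} Let $\varphi_1=\varrho*\varrho$, where $\varrho\in C_{\rm c}^\infty$ is radial, nonnegative and nontrivial. Since $\widehat{\varphi_1}\ge0$, the function $f_1=-\fl\varphi_1$ satisfies $f_1(0)<0$ and $\Delta f_1(0)>0$. Let $\varphi_2\in C^\infty_{\rm c}(\R^d\setminus\{0\})$ be radial, nonnegative and nontrivial. Near the origin $f_2=-\fl\varphi_2=K*\varphi_2$, so $f_2(0)>0$ and $\Delta f_2(0)>0$. We take $\varphi=\varphi_1+\ell\varphi_2$, with $\ell$ close to $\ell_0=-f_1(0)/f_2(0)$. By radial symmetry, $\nabla^2f\ge c_0\,{\rm Id}$ in a ball $B_{2\rho}$, uniformly in $\ell$.

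Let $\zeta(x)\in[0,1]$ be smooth, equal to $0$ in $B_\rho$ and to $1$ outside $B_{2\rho}$. Let $\mathbf e$ be a unit vector. If $C_1$ is large, the function $\phi=\frac{c_0}2T_\veps-C_1t_+^\alpha\zeta$ lies below $G_\veps[\partial_{\mathbf{ee}}f]$ outside $B_{2\rho}$. Moreover, $(\LL+V_\veps)\phi\le\frac{c_0}2+Ct^\alpha\le c_0$ for $t\le t_*$, where $t_*>0$ does not depend on $\ell$ or $\veps$. By Lemma~\ref{lem:MP},
\begin{equation}\label{eq:convex}
 G_\veps[\partial_{\mathbf{ee}}f](0,t)\ge\tfrac{c_0}2T_\veps(0,t)\qquad\text{for }t\le t_* .
\end{equation}

For $\ell=\ell_0$ we have $f(0)=0$, so $v(0,t_*/2)>0$ by Lemma~\ref{lem:WtoV}. By the $L^\infty$ contraction, this remains true for some $\ell<\ell_0$, which we now fix. Then $f\le-\eta<0$ in a small ball around the origin. Let $\zeta'(x)$ be a cutoff that vanishes near the origin and equals $1$ outside this ball. Lemma~\ref{lem:MP} and \eqref{eq:limit} give $v\le Ct^\alpha\zeta'$ for small $t$. Hence $t_0\coloneqq\tau(0)\in(0,t_*)$.

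We use Lemma~\ref{lem:tangent}(b) with $x_0=0$ and $a=-c_1|y|^2$. In this case $R_\xi=\frac12\nabla^2f\,y\cdot y+O(|y|^3)$ uniformly in $\R^d$, and $\nabla v_\veps(0,t)=0$. By \eqref{eq:derivs} and \eqref{eq:convex}, for small $c_1$ and $y$ we get
\[
 v_\veps(y,e^at)-v_\veps(0,t)\ge\big(\tfrac{c_0}4-Cc_1-C|y|\big)|y|^2\,T_\veps(0,t)\ge0\qquad\text{for }t\le t_* .
\]
It follows that
\begin{equation}\label{eq:parab}
 \tau(y)\le t_0-c_2|y|^2\qquad\text{for small }y .
\end{equation}

\noindent\emph{Step 2: the barrier.} Write $\varsigma=t_0-t>0$. Fix $\vartheta\in(0,\alpha)$ with $2\vartheta<d-2s$, and let
\[
 \Phi=\Big(\frac{\varsigma}{|x|^2}\Big)^{\vartheta},\qquad\vartheta'=\vartheta\Big(1-\frac\alpha s\Big)>0 .
\]
By \eqref{eq:marchaud} and \eqref{eq:Riesz}, $\LL\Phi=\Phi\,(c|x|^{-2s}-C\varsigma^{-\alpha})$ for $x\ne0$. This is negative only if $|x|^2\ge c\varsigma^{\alpha/s}$, and in that region $\Phi\le C\varsigma^{\vartheta'}$. Hence $\LL\Phi\ge-C\varsigma^{\vartheta'-\alpha}$. On the other hand, \eqref{eq:marchaud} gives $\LL\big(\min\{\varsigma,1\}^{\vartheta'}\big)\le-c\varsigma^{\vartheta'-\alpha}$ for $\varsigma\le1/2$. Let
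\[
 b=\big(1-2c_2^{-\vartheta}\Phi+C_2\min\{\varsigma,1\}^{\vartheta'}\big)_+ .
\]
This function is bounded and continuous for $t<t_0$. If $C_2$ is large, then $\LL b\le0$ in $\{b>0,\ \varsigma<1/2\}$. By \eqref{eq:parab}, $\Phi\ge c_2^\vartheta$ on the contact set near $(0,t_0)$, so $b$ vanishes there. Lemma~\ref{lem:barrier}(b) with $t_2=t_0$ gives $T\ge cb$ near $(0,t_0)$, for $t<t_0$.

For each small $x\ne0$ we have $b(x,t)\to1$ as $t\uparrow t_0$. Since $T$ is nondecreasing in time, $T(x,t)\ge c$ for $t\ge t_0$. By \eqref{eq:T}, $v(x,t)\ge c(t-t_0)$ for $t>t_0$ close to $t_0$. It remains to let $x\to0$.
\end{proof}

\section{Open problems}\label{sec:open}

The following questions are not settled here.
\begin{enumerate}[\rm(a)]
\item \emph{The modulus of continuity of $\partial_tu$.} We have identified the optimal regularity in time for $\alpha>2s$, and for $\alpha<s$ with $d>2s$. For $s\le\alpha\le2s$ we only prove that $\partial_tu$ is continuous. The growth $\psi^{1+s}$ at regular points and the almost quadratic growth at singular points suggest the H\"older exponent $\min\{s,\alpha/s-1\}$ when $s<\alpha\le2s$. The case $d=1$, $s\ge1/2$, $\alpha<s$ is also left open.
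\item \emph{Higher regularity.} Our exponent $\beta$ is not explicit. Since the past of the free boundary leaves a trace inside $\Omega$, it is not clear how smooth $\tau$ should be near regular points.
\item \emph{General initial data.} The theory of \cite{dTQR} allows $u(\cdot,0)\ge\varphi$. The contact set may then grow, and the monotonicity on which Sections~\ref{sec:quot} and~\ref{sec:reg} rely is lost.
\end{enumerate}

\appendix
\section{Some facts about the fractional Laplacian}

For $\sigma\in(0,1)$, let $P_r^\sigma(y)=c_{d,\sigma}r^{2\sigma}(|y|^2+r^2)^{-(d+2\sigma)/2}$ be the extension kernel of \cite{CS}, normalized to have unit mass. Its Fourier transform is $\frac{2^{1-\sigma}}{\Gamma(\sigma)}(r|\xi|)^\sigma K_\sigma(r|\xi|)$, where $K_\sigma$ is the modified Bessel function. Since $(\varrho^sK_s)'=-\varrho^sK_{1-s}$, we obtain
\begin{equation}\label{eq:CS}
 P_r^s*w-w=-c_s\int_0^r\rho^{2s-1}P_\rho^{1-s}*\fl w\dd\rho,\qquad c_s=\frac{2^{1-2s}\Gamma(1-s)}{\Gamma(s)} .
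\end{equation}
By approximation, this holds whenever $w$ is bounded and continuous and $\fl w$ is bounded.

Splitting the integral that defines $\fl g$ at $|y|=h$ gives
\begin{equation}\label{eq:interp}
 \|\fl g\|_{L^1}\le Ch^{-2s}\big(\|g\|_{L^1}+h^2\|\nabla^2g\|_{L^1}\big).
\end{equation}

We use three classical computations. The first is due to Getoor \cite{Get}:
\begin{equation}\label{eq:Getoor}
 \fl(R^2-|x|^2)_+^s\ \text{ equals a positive constant, independent of $R$, in }B_R .
\end{equation}
Next, for $0<\gamma<2s$, at the points where $\ell(x)=p\cdot x+q$ is positive and for $t>0$,
\begin{equation}\label{eq:power}
 \begin{gathered}
 \fl\ell_+^\gamma=|p|^{2s}\,\Xi(\gamma)\,\ell^{\gamma-2s},\qquad\Xi(\gamma)=\frac{\Gamma(1+\gamma)\Gamma(2s-\gamma)}\pi\sin\pi(s-\gamma),\\
 \ca t_+^\gamma=\frac{\Gamma(1+\gamma)}{\Gamma(1+\gamma-\alpha)}t^{\gamma-\alpha}.
 \end{gathered}
\end{equation}
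The last formula is valid for every $\gamma>0$. Finally, by the composition formula for Riesz potentials,
\begin{equation}\label{eq:Riesz}
 \fl|x|^{-q}=c\,|x|^{-q-2s}\quad\text{with }c>0,\qquad\text{if }0<q<d-2s .
\end{equation}

\begin{lemma}\label{lem:Poisson}
Let $\sigma\in(0,1)$, and let $W\in C^\infty_{\rm b}(\R^d)$ satisfy $W\le C_0$, $W\ge-C_0$ and $(-\Delta)^\sigma W\le C_0$. For $0<x_d\le1$,
\[
 W(x)\le\int_{\{y_d<0\}}c\,\frac{x_d^\sigma}{|y_d|^\sigma|x-y|^d}\,W(y)\dd y+CC_0\,x_d^\sigma,
\]
where $c$ normalizes the kernel to have unit mass and $C$ depends only on $d$ and $\sigma$.
\end{lemma}

\begin{proof}
The kernel is the Poisson kernel of the half-space for $(-\Delta)^\sigma$; see \cite{Bog}. Hence the integral, continued by $W$ in $\{x_d\le0\}$, is a continuous function $H$ with $|H|\le C_0$ and $(-\Delta)^\sigma H=0$ in $\{x_d>0\}$. Let $b=(x_d(2-x_d))_+^\sigma+(x_d)_+^\sigma$. By \eqref{eq:Getoor} in one dimension and \eqref{eq:power}, $(-\Delta)^\sigma b$ is a positive constant in the strip $\{0<x_d<1\}$. Also $b\ge1$ for $x_d\ge1$. The maximum principle in the strip gives $W-H\le CC_0b$.
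\end{proof}

\end{document}
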